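\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\Pr}{\mathbb{P}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Clique decompositions of random graphs near the threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $r\ge3$. We prove that once $p$ exceeds $n^{-2/(r+1)}$ by a power of $\log n$, divisibility is essentially the only obstacle to partitioning the edges of $G(n,p)$ into copies of $K_r$. With high probability, edge-disjoint copies cover all but $O(n)$ edges, and the number left over is asymptotically what the vertex degrees force. Random regular graphs of the corresponding degree have exact decompositions. The exponent of $n$ is best possible. For triangles this proves a conjecture of Yuster up to a power of $\log n$. Earlier results needed $p\ge n^{-1/3+\eps}$ for triangles and $p\ge n^{-1/(r+1/2)+\eps}$ in general.
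\end{abstract}

\section{Introduction and results}

Let $G(n,p)$ be the binomial random graph on $[n]=\{1,\ldots,n\}$, and write \emph{whp} for `with probability tending to $1$ as $n\to\infty$'. A \emph{$K_r$-packing} of a graph is a set of edge-disjoint copies of $K_r$ in it. The uncovered edges form the \emph{leave}, and a packing with empty leave is a \emph{$K_r$-decomposition}. A graph with a $K_r$-decomposition is \emph{$K_r$-divisible}: its degrees are multiples of $r-1$, and its number of edges is a multiple of $\binom r2$.

The problem of partitioning the \emph{vertices} of $G(n,p)$ into copies of $K_r$ is well understood. Johansson, Kahn and Vu~\cite{JKV} found the order of the threshold. Riordan~\cite{Riordan} and Heckel~\cite{Heckel} found the constant, by showing that the copies of $K_r$ contain a binomial random hypergraph and applying a theorem of Kahn~\cite{Kahn}. Riordan points out that this comparison should fail once a typical edge has a substantial chance of lying in a $K_r$, which happens at $p\asymp n^{-2/(r+1)}$, and raises the question of what holds for larger $p$.

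This is also the density at which it begins to make sense to partition the \emph{edges}. For $p\le n^{-2/(r+1)}$, each edge lies in no $K_r$ with probability bounded away from $0$. Yuster~\cite{Yuster} conjectured that a triangle packing with a leave of only $O(n)$ edges exists as soon as $p$ is a suitable constant times $\sqrt{\log n/n}$. Our main result gives this up to a power of $\log n$, for every clique size.

Write $\bar d(v)$ for the remainder when the degree of $v$ is divided by $r-1$. Any leave has at least $\frac12\sum_v\bar d(v)$ edges.

\begin{theorem}\label{thleave}
For each $r\ge3$ there is a constant $C$ such that, if $p\ge n^{-2/(r+1)}(\log n)^C$, then whp $G(n,p)$ has a $K_r$-packing whose leave has $\frac12\sum_v\bar d(v)+o(n)$ edges.
\end{theorem}

If $p$ is also bounded away from $1$, then the remainders are asymptotically uniform and pairwise independent. So whp the smallest leave has $(\frac{r-2}4+o(1))n$ edges.

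Results of this kind for dense random graphs follow from the work of Keevash~\cite{Keevash} on designs. To our knowledge the best previous bounds are those of Delcourt, Kelly and Postle~\cite{DKP}. They obtained a leave of $O(n)$ edges for $p\ge n^{-1/3+\eps}$ when $r=3$, and for $p\ge n^{-1/(r+1/2)+\eps}$ in general. Smaller densities have been reached for \emph{fractional} triangle decompositions: $n^{-4/11+o(1)}$ by Mahabaduge and Simkin~\cite{MS}, and $n^{-1/2+o(1)}$ by Joos and Smith~\cite{JS}.

\subsection{Extensions}

We deduce Theorem~\ref{thleave} from a statement about exact decompositions.

\begin{theorem}\label{thexact}
For each $r\ge3$ there is a constant $C$ such that, if $p\ge n^{-2/(r+1)}(\log n)^C$, then whp $G=G(n,p)$ has the following property. Every $K_r$-divisible graph $G'\supseteq G$ on $[n]$ with $\Delta(G'-G)\le pn/(\log n)^C$ has a $K_r$-decomposition.
\end{theorem}

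\begin{corollary}\label{creg}
For each $r\ge3$ there is a constant $C'$ such that the following holds. Suppose that $n^{(r-1)/(r+1)}(\log n)^{C'}\le d\le n/(\log n)^{C'}$, that $r-1$ divides $d$, and that $r(r-1)$ divides $dn$. Then whp the random $d$-regular graph $G_{n,d}$ has a $K_r$-decomposition.
\end{corollary}
\begin{proof}
Dudek, Frieze, Ruci\'nski and \v{S}ileikis~\cite{DFRS} showed that if $\gamma<1/2$ is at least a large constant times $(d/n+\log n/d)^{1/3}$, then $G_{n,d}$ can be coupled so that whp it contains $G=G(n,(1-2\gamma)d/n)$. Take $\gamma=(\log n)^{-C-1}$, with $C$ as in Theorem~\ref{thexact} and $C'$ large. Whp $\Delta(G_{n,d}-G)\le3\gamma d$, so Theorem~\ref{thexact} applies.
\end{proof}

Larger values of $d$ are covered by~\cite{DKP}. Most of our work goes into the following absorbing statement.

\begin{theorem}\label{thabs}
For each $r\ge3$ there is a constant $a$ such that the following holds. If $(\log n)^a\le pn^{2/(r+1)}\le n^{o(1)}$, then with probability at least $1-n^{-4}$ the graph $G(n,p)$ has a subgraph $A$ such that $A\cup L$ has a $K_r$-decomposition for every $K_r$-divisible graph $L$ on $[n]$ that is edge-disjoint from $A$ and has $\Delta(L)\le pn/(\log n)^a$.
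\end{theorem}

The usual way to absorb a piece of the leave is to find a bounded-size gadget attached to it, and this needs a larger $p$. We use a global argument instead. The union of a random packing has, by counting, nearly as many decompositions as an entropy upper bound allows. This forces the decompositions to be evenly spread, so a new decomposition chosen at random will usually contain cliques that we would like to discard.

The idea that near-maximal entropy gives even weights comes from~\cite{JKV}. The upper bound is proved by the method of Radhakrishnan~\cite{Rad} and Linial and Luria~\cite{LL}. Planting a solution and then resampling it is the mechanism behind the spread lemma~\cite{FKNP,MNSZ}. We also use the symmetrization trick of Vapnik and Chervonenkis~\cite{VC}, and gadgets that stand in for missing edges, in the spirit of~\cite{DKP}.

Section~\ref{sec_prelim} collects the tools. The entropy estimate is proved in Section~\ref{sec_ent}, and in Section~\ref{sec_sites} it is used to absorb most members of a family of randomly placed small graphs. In Section~\ref{sec_abs} we reduce an arbitrary leave to such families and prove Theorem~\ref{thabs}. Theorems~\ref{thleave} and~\ref{thexact} are proved in Section~\ref{sec_main}, and Section~\ref{sec_q} lists some open questions.

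\section{Preliminaries}\label{sec_prelim}

Fix $r\ge3$, and put $h=\binom r2$ and $\ell=\log n$. A \emph{clique} is a copy of $K_r$, and we drop the prefix $K_r$ from `packing', `divisible' and `decomposable'. Graphs are identified with their edge sets, and are added as multigraphs. We take $n$ large and ignore rounding where it does not matter. The exponent in $\ell^{O(1)}$ always depends only on $r$. An event holds \emph{wvhp} (with very high probability) if it fails with probability at most $\ell^{O(1)}n^{-5}$.

Until the end of Section~\ref{sec_abs},
\[
 q=wn^{-2/(r+1)},
\]
where $w=n^{o(1)}$ is at least a sufficiently large power of $\ell$. A graph on $[n]$ is \emph{sparse} if its maximum degree is at most $n^{1-1/(r+1)}$.

Since $\binom v2-1=(v-2)(v+1)/2$, we have
\begin{equation}\label{bal1}
 n^{v(F)-2}q^{e(F)-1}\ge w\qquad\text{if $F\subseteq K_r$ and $v(F)\ge3$.}
\end{equation}
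A \emph{clique tree} is built from a clique by repeatedly attaching a new clique along an existing edge, using $r-2$ new vertices. By induction on the number of cliques, any subgraph $F$ of a clique tree with $v(F)\ge2$ has $e(F)-1\le(v(F)-2)(r+1)/2$. Hence
\begin{equation}\label{bal2}
 n^{v(F)-2}q^{e(F)-1}\ge1 .
\end{equation}

We often split $G(n,p)$ by colouring its edges independently. Each colour class is a binomial random graph. Given some of the classes, with union $F_0$, each other class is a binomial subgraph of $K_n-F_0$ with at least its original edge probability.

We use two standard inequalities for functions of $n^{O(1)}$ independent indicator variables.

\emph{Janson's inequality}~\cite{Janson}. Let $X$ be a sum of products of the variables. Let $\overline\Delta$ be the sum of $\E[II']$ over ordered pairs of terms $I,I'$ that share a variable, including $I=I'$. Then $\Pr(X\le\E X/2)\le\exp(-(\E X)^2/(8\overline\Delta))$.

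\emph{The Kim--Vu inequality}~\cite{KV}. Let $X$ be a multilinear polynomial of bounded degree with non-negative coefficients. Suppose that all its partial derivatives of positive order have expectation at most $E'$, and let $E\ge\max\{\E X,E'\}$. Then $|X-\E X|\le\ell^{O(1)}\sqrt{EE'}$ with probability at least $1-n^{-20}$.

We also need three deeper results. A random graph $A$ is \emph{$\kappa$-spread} if $\Pr(S\subseteq A)\le\kappa^{e(S)}$ for every graph $S$.

\begin{theorem}[\cite{FKNP}]\label{thspread}
Let $A$ be a $\kappa$-spread random subgraph of a graph $H$ on $[n]$. Then wvhp a binomial subgraph of $H$ with edge probability $\kappa\ell^3$ contains a graph in the support of $A$.\qed
\end{theorem}
The result in~\cite{FKNP} gives probability at least $1/2$ at density $O(\kappa\ell)$; the form above follows by taking the union of $10\ell$ independent copies.

An \emph{absorber} for a divisible graph $Z$ is a graph $Y$, edge-disjoint from $Z$, such that $Y$ and $Y+Z$ are both decomposable. The next theorem concerns complete host graphs, and its absorbers will serve only as patterns.

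\begin{theorem}\label{thdense}
\textup{(a)~\cite{BKLO,GKLO}} Every divisible graph $Z$ has an absorber, possibly with additional vertices, in which $V(Z)$ is an independent set.

\textup{(b)~\cite{DP}} If $\sqrt n\log n\le\Delta=o(n)$, then every divisible graph on $[n]$ with maximum degree at most $\Delta$ has an absorber on $[n]$ with maximum degree $O(\Delta)$.\qed
\end{theorem}

\begin{theorem}[\cite{EGJ}]\label{thnibble}
Fix $\delta\in(0,1)$, let $\eps=\delta/(50h^2)$, and let $\Delta$ be large. Let $\mathcal H$ be an $h$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$, and at most $\exp(\Delta^{\eps^2})$ hyperedges. Given at most $\exp(\Delta^{\eps^2})$ sets $\mathcal F$ of hyperedges, each of size at least $\Delta^{1+\delta}$, there is a matching that contains $(1\pm\Delta^{-\eps})|\mathcal F|/\Delta$ members of each $\mathcal F$.\qed
\end{theorem}

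The following lemma lets us find random families of cliques inside a random graph. It plays the part that Riordan's coupling~\cite{Riordan} plays for factors.

\begin{lemma}\label{lspread}
Let $A$ be the union of a random family of \emph{objects}, each a copy of a clique tree from a fixed finite list. Suppose that for all edge-disjoint graphs $F_1,\ldots,F_k$ without isolated vertices, the probability that they lie in $k$ distinct objects is at most $\prod_iO(q\ell n^{2-v(F_i)})$. Then there is an isomorphism-invariant class $\cS$ of graphs such that $A\in\cS$ whp and, for every graph $S$,
\[
 \Pr(S\subseteq A\text{ and }A\in\cS)\le(q\ell^{O(1)})^{e(S)}.
\]
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{parts}
 \Pr(S\subseteq A)\le\sum\prod_iO\bigl(q\ell n^{2-v(F_i)}\bigr),
\end{equation}
summed over the partitions of $S$ into subgraphs $F_i$ of the listed clique trees. By \eqref{bal2}, each factor is $O(\ell q^{e(F_i)})$. There are at most $e(S)^{e(S)}$ partitions, so $\Pr(S\subseteq A)\le(q\ell^{O(1)})^{e(S)}$ whenever $e(S)=O(\ell)$.

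Let $F$ be one of these subgraphs, with a marked edge, and let $xy$ be a pair of vertices. Let $X$ count the embeddings of $F$ in $A\cup\{xy\}$ that take the marked edge to $xy$. Expand $\E X^{\lceil\ell\rceil}$, choosing the embeddings one at a time. An embedding that meets $xy$ and the earlier embeddings in $F'\subseteq F$ contributes a factor at most
\[
 \ell^{O(1)}n^{v(F)-v(F')}q^{e(F)-e(F')}\le\ell^{O(1)}n^{v(F)-2}q^{e(F)-1},
\]
by \eqref{bal2} for $F'$. By Markov's inequality, whp $X\le\ell^{O(1)}n^{v(F)-2}q^{e(F)-1}$ for all $F$ and $xy$. Let $\cS$ be the class of graphs satisfying these bounds.

As $\cS$ is closed under taking subgraphs, we may assume that $S\in\cS$. Generate the partitions in \eqref{parts} by repeatedly choosing the part that contains the first uncovered edge. The choices of a part isomorphic to $F$ have total weight at most $\ell^{O(1)}q^{e(F)}$. There are $O(1)^{e(S)}$ sequences of isomorphism types, and the result follows.
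\end{proof}

\section{The entropy estimate}\label{sec_ent}

Let $\Omega_0=\Gamma_0$ be a clique, called the \emph{core}, with one vertex marked as the \emph{root}. For $i=1,2,3$, form $\Omega_i$ from $\Omega_{i-1}$ by attaching a new clique along each edge of $\Gamma_{i-1}$, and let $\Gamma_i=\Omega_i-\Omega_{i-1}$. The cliques added at step $i$ form \emph{layer $i$}, and the core is layer $0$.

Fix a \emph{type} $i\in\{1,2\}$, and write $\Omega=\Omega_i$, $\Gamma=\Gamma_i$ and $\widehat\Omega=\Omega_{i+1}$. Let $\cP$ be the set of cliques in layers $i,i-2,\ldots$, and let $\cN$ be layer $i-1$. Then
\begin{itemize}
\item $\cP$ decomposes $\Omega$;
\item $\cN$ decomposes $\Omega-\Gamma$, so $\Gamma$ is divisible;
\item $\cN$ and the \emph{outer} cliques, meaning those of layer $i+1$, decompose $\widehat\Omega$.
\end{itemize}
A \emph{site} is a map $x:V(\Omega)\to[n]$. If $x$ is injective, its \emph{boundary} $\Gamma(x)$ is the image of $\Gamma$. A \emph{random site rooted at $u$} sends the root to $u$ and the other vertices to independent uniform points of $[n]$.

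The relevance of these definitions is as follows. Suppose that only the boundary of a site is really present. We can pretend that all of $\Omega$ is present and cover it by $\cP$. If some other decomposition uses $\cN$, then deleting $\cN$ removes exactly the imaginary edges.

Fix a constant $\alpha\in(0,1/2)$ and a sparse graph $F_0$. Put
\[
 \gamma=e(\Gamma),\qquad M=qn^2,\qquad m=(\alpha/\gamma)^2qn,
\]
and give each vertex $m$ \emph{slots}.

\begin{definition}
A \emph{configuration} $X$ consists of a choice $\sigma$ of $\alpha m$ \emph{closed} slots at each vertex, the other slots being \emph{open}, and the following \emph{objects}:
\begin{itemize}
\item a list of $M$ embeddings of $K_r$ in $K_n$, the \emph{free} cliques;
\item for each closed slot at $u$, an embedding of $\Omega$ with root $u$;
\item for each open slot at $u$, an embedding of $\widehat\Omega$ with root $u$.
\end{itemize}
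The objects must form an \emph{admissible} family. This means that they are edge-disjoint from each other and from $F_0$, and that each vertex is a non-root vertex of at most $qn\ell$ of them.
\end{definition}

Let $A(X)$ be the union of the objects. The configuration gives a decomposition of $A(X)$, which uses $\cP$ in each closed slot and $\cN$ in each open slot. Let $\Phi(X)$ record the graph $A(X)$ and the embedding of $\Omega$ in every slot. It does not record $\sigma$. Configurations with the same value of $\Phi$ are \emph{partners}.

Consider an admissible family of $O(M)$ objects, with $O(m)$ rooted at each vertex. Its union has maximum degree $O(qn\ell)$, and only $O(n/\ell)$ vertices have reached the limit $qn\ell$. Therefore:
\begin{itemize}
\item[$(*)$] a further object, with independent uniform non-root vertices, keeps the family admissible with probability $1-O(1/\ell)$.
\end{itemize}
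Now let $X$ be a uniformly random configuration. By $(*)$, given $\sigma$ and all other objects, each object takes any given value with probability at most $1+O(1/\ell)$ times the probability for independent uniform vertices. With independent uniform vertices, the expected number of objects containing a given graph $F$ without isolated vertices is $O(qn^{2-v(F)})$. Hence
\begin{equation}\label{objs}
 \Pr(F_1,\ldots,F_k\text{ lie in distinct objects})\le\prod_iO\bigl(qn^{2-v(F_i)}\bigr).
\end{equation}

\begin{lemma}\label{lent}
Let $X$ be a uniformly random configuration, and let $X'$ be a uniformly random partner of $X$. The expected number of slots that are closed in both is at most $2\alpha^2nm$.
\end{lemma}
\begin{proof}
Write $H$ for entropy and $\Phi=\Phi(X)$. Let $j=nm$ be the number of slots, let $M_1=\gamma(1-\alpha)j$ be the number of outer cliques, and put $M'=M+M_1$. Let $N_\sigma=\binom m{\alpha m}^n$. Placing the objects one at a time and using $(*)$,
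\begin{equation}\label{e1}
 H(X)\ge\log N_\sigma+\bigl(rM+(v(\Omega)-1)j+(r-2)M_1\bigr)\log n-o(M).
\end{equation}
The graph $A(X)$ has $b=M+(h-1)M'$ edges outside the copies of $\Omega$ in the slots, so
\begin{equation}\label{e2}
 H(\Phi)\le(v(\Omega)-1)j\log n+b\log\frac{en^2}{2b}.
\end{equation}

Let $\cT$ be the set of free and outer cliques, and let $A^\circ$ be their union. Then $\sigma$ and $\Phi$ determine $A^\circ$. Together with $\cT$ they determine $X$, up to the order of the free cliques and the labelling of vertices. Thus
\begin{equation}\label{e3}
 H(X\mid\sigma,\Phi)\le H(\cT\mid A^\circ)+\log\bigl(M!\,r!^M(r-2)!^{M_1}\bigr).
\end{equation}

To bound $H(\cT\mid A^\circ)$, put $\rho=2hM'/n^2$ and $D=n^{r-2}\rho^{h-1}/(r-2)!$. Call a clique of $A^\circ$ \emph{degenerate} if two of its edges lie in the same object. Condition on $\sigma$. With independent uniform vertices, by symmetry, the expected number of objects that put a given pair into $A^\circ$ is at most $(1+o(1))\rho$. So the expected number of non-degenerate cliques is at most $(1+o(1))\binom nr\rho^h$. By \eqref{objs} and \eqref{bal1}, the expected number of degenerate cliques is $O(n^rq^h/w)$. Since $A^\circ$ has $hM'$ edges, an average edge lies in expectation in at most $(1+o(1))D$ non-degenerate cliques and $o(D)$ degenerate ones.

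Give the edges of $A^\circ$ independent uniform labels in $[0,1]$. In decreasing order of label, reveal the member of $\cT$ containing each edge. An edge $e$ with label $t$ is the first in its clique with probability $t^{h-1}$, and otherwise it reveals nothing new. If it is first, its clique must avoid all cliques revealed so far. A non-degenerate clique through $e$ has its other edges in $h-1$ distinct further members of $\cT$, so it is still possible with probability $t^{h(h-1)}$. The chain rule and Jensen's inequality give
\begin{align}
 H(\cT\mid A^\circ)&\le hM'\int_0^1t^{h-1}\log\bigl(o(D)+Dt^{h(h-1)}\bigr)\,dt\notag\\
 &=M'\bigl(\log D-(h-1)+o(1)\bigr).\label{e4}
\end{align}

We have $H(\sigma\mid\Phi)=H(X)-H(\Phi)-H(X\mid\sigma,\Phi)$. Substituting \eqref{e1}--\eqref{e4} and using Stirling's formula, we find that $H(\sigma\mid\Phi)-\log N_\sigma$ is at least
\[
 M\log\frac{en^2}{2hM}+(h-1)M'\log\frac{en^2}{2hM'}-b\log\frac{en^2}{2b}-o(M).
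\]
As $b=M+(h-1)M'$ and $\log y\le y-1$, it follows that
\begin{align*}
 \log N_\sigma-H(\sigma\mid\Phi)&\le M\log\frac{hM}b+(h-1)M'\log\frac{hM'}b+o(M)\\
 &\le\frac{(h-1)M_1^2}b+o(M)\le(\alpha^2+o(1))j.
\end{align*}
The last step uses $b\ge hM$, $M_1\le\gamma j$ and $j=(\alpha/\gamma)^2M$.

By symmetry each slot $i$ is closed with probability $\alpha$, so its state $\sigma_i$ satisfies $\sum_iH(\sigma_i)=\log N_\sigma+O(n\ell)$. Since $n\ell=o(j)$, subadditivity gives
\[
 \sum_i\bigl(H(\sigma_i)-H(\sigma_i\mid\Phi)\bigr)\le(\alpha^2+o(1))j.
\]
Let $\pi_i$ be the probability that slot $i$ is closed given $\Phi$. By Pinsker's inequality, the $i$th term above is at least $2\E(\pi_i-\alpha)^2$. The expectation in the lemma is $\sum_i\E\pi_i^2=\alpha^2j+\sum_i\E(\pi_i-\alpha)^2$, which is at most $2\alpha^2j$.
\end{proof}

\section{Absorbing random sites}\label{sec_sites}

Say that a graph $A$ \emph{absorbs all but $t$} of the sites $x_1,\ldots,x_s$ if there is a set $I$ of at least $s-t$ indices such that the $x_i$, $i\in I$, are injective and $A+\sum_{i\in I}\Gamma(x_i)$ is decomposable.

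Lemma~\ref{lent} is an average over very many slots. We now turn it into a statement about any number of sites, with prescribed roots and an exponentially small failure probability.

\begin{lemma}\label{lsite}
Fix a type and constants $\eta>0$ and $\lambda\ge4$, and let $U\subset[n]$ have size at most $\lceil n/2\rceil$. Wvhp $G(n,q\ell^{O(1)})$ contains a decomposable graph $A$ with the following property. Let $u_1,\ldots,u_s\in U$, with no vertex appearing more than $qn/\ell$ times, and let $x_1,\ldots,x_s$ be independent random sites rooted at these vertices. Then $A$ absorbs all but $\eta s$ of the sites with probability at least $1-e^{-\lambda s}$.
\end{lemma}
\begin{proof}
Let $0<\delta\le\eta/4$ be small in terms of $\eta$ and $\lambda$, and take $\alpha=\delta^2/120$. For partners $X,X'$, call a vertex \emph{good} if at most $\delta\alpha m$ of its slots are closed in both.

\smallskip\noindent\emph{One configuration.}
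Fix a sparse $F_0$ and a sequence $\mathbf u=(u_1,\ldots,u_s)$ in $[n]$ with multiplicities at most $qn/\ell\le\delta\alpha m$. Let $X$ be a uniformly random configuration, independent of the sites. Let $\cE$ be the event that $X$ has a partner for which $u_i$ is good for all but at most $\delta s$ indices $i$. We claim that
\begin{equation}\label{ghost}
 \Pr\bigl(\cE\text{ holds and $A(X)$ does not absorb all but $\eta s$ sites}\bigr)\le e^{-2\lambda s}.
\end{equation}

Add $x_1,x_2,\ldots$ to $X$ in turn as further closed objects, skipping any that would destroy admissibility. By $(*)$, more than $\eta s/2$ are skipped with probability at most $2^sO(1/\ell)^{\eta s/2}$.

Fix $J\subseteq[s]$, and condition on the event that $X$ together with the $x_i$, $i\in J$, is admissible. The enlarged family is then uniformly distributed, so the closed objects rooted at any one vertex are exchangeable. Condition further on $\sigma$, on the free cliques and open objects, and on the \emph{unordered} set of closed objects at each vertex.

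If $\cE$ holds, then we can select $\alpha m$ closed objects at each vertex so that, with the free cliques and open objects, they form a configuration $X_1$ with a partner $X_1'$ as in $\cE$. Whenever such a pair $X_1,X_1'$ exists, fix one \emph{depending only on the data we have conditioned on}. Call a closed object \emph{switched} if it belongs to $X_1$ and its slot is open in $X_1'$.

At a good vertex, at most $2\delta\alpha m$ closed objects are not switched. The sites $x_i$ rooted there are a sample without replacement from the closed objects, and at least $\alpha m$ objects remain at each draw. So each is unswitched with conditional probability at most $2\delta$. Hence, except with probability $2^s(2\delta)^{\eta s/4}$, all but $\delta s+\eta s/4\le\eta s/2$ of the $x_i$, $i\in J$, are switched.

Let $I$ index the switched $x_i$. Take the decomposition of $A(X_1)$ given by $X_1'$. Delete the cliques $\cN$ of $x_i$ for $i\in I$, and delete the cliques $\cP$ of the other $x_i$ in $X_1$. Then add the cliques $\cP$ of each closed object of $X$ that is not in $X_1$. The result is a decomposition of $A(X)+\sum_{i\in I}\Gamma(x_i)$. Summing over $J$, the probability in \eqref{ghost} is at most
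\[
 2^sO(1/\ell)^{\eta s/2}+4^s(2\delta)^{\eta s/4},
\]
which proves the claim for small $\delta$.

Call $X$ \emph{deceptive} for $\mathbf u$ if $\cE$ holds but, given $X$, the probability that $A(X)$ fails to absorb all but $\eta s$ sites exceeds $e^{-\lambda s}$. By \eqref{ghost}, this has probability at most $e^{-\lambda s}$.

\smallskip\noindent\emph{Several configurations.}
Let $k=\lceil3\ell\rceil$. Generate uniformly random configurations $X^{(1)},\ldots,X^{(k)}$ in turn, each time taking $F_0$ to be the union of the earlier ones. Let $A$ be their union, which is decomposable. For a given $\mathbf u$, at least $k/2$ of them are deceptive with probability at most $2^ke^{-\lambda sk/2}\le n^{-3s}$. Whp this happens for no $\mathbf u$.

Choose a random partner for each configuration. By Lemma~\ref{lent}, the expected number of vertices that are not good for a given pair is at most $2\alpha n/\delta$. Call a vertex \emph{reliable} if it is good for all but at most $\delta k/3$ of the pairs. The expected number of unreliable vertices is at most $6\alpha n/\delta^2=n/20$. So with probability at least $4/5$ there are at least $3n/4$ reliable vertices.

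If all $u_i$ are reliable, then $\cE$ holds for at least $2k/3$ of the configurations, and one of these is not deceptive. The other configurations keep their own decompositions. Thus $A$ has the property in the lemma, with the set of reliable vertices in place of $U$.

\smallskip\noindent\emph{Embedding.}
By \eqref{objs}, Lemma~\ref{lspread} applies to $A$. Condition on $A\in\cS$ and on the two events just described; together these have probability at least $1/2$. Choose a uniformly random permutation $\pi$ of $[n]$ subject to $\pi^{-1}(U)$ consisting of reliable vertices. Then $\pi A$ has the required property.

The map $\pi^{-1}$ sends $v$ given vertices to prescribed places with probability at most $(6/n)^v$. This is at most $6^v$ times the probability for an unrestricted random permutation. The unconditioned law of $A$ is invariant under permutations, so for non-empty $S$ the probability that $S\subseteq\pi A$ is at most
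\[
 2\cdot36^{e(S)}\,\Pr(S\subseteq A\text{ and }A\in\cS)\le(q\ell^{O(1)})^{e(S)}.
\]
Now apply Theorem~\ref{thspread}.
\end{proof}

\section{Proof of Theorem~\ref{thabs}}\label{sec_abs}

\subsection{Gadgets}

A \emph{gadget} on a pair $e$ consists of a clique $Q_e\supset e$ and, for each edge $f$ of $Q_e-e$, a clique $P_f$ attached along $f$. The $P_f$ are its \emph{petals}. A gadget has $g=(r-2)h$ distinct \emph{new} vertices, and we view it as a point of $[n]^g$. It \emph{lies in} a set $B$ of cliques if all its petals belong to $B$. The pair $e$ itself need not be an edge of anything. Put
\[
 e^-=Q_e-e,\qquad e^+=\sum_f(P_f-f),
\]
so that the petals add up to $e^-+e^+$.

Given a gadget on each edge of a graph $H$, let $H^\pm=\sum_{e\in H}e^\pm$, and let $\Pi(H)=H^-+H^+$ be the sum of all the petals. Then
\begin{equation}\label{id1}
 H+\Pi(H)=\sum_{e\in H}Q_e+H^+.
\end{equation}
In particular, $H^-$ and $H^+$ are divisible if $H$ is. Suppose that $Y$ is an absorber for $Z$, and that $\cK_1$ and $\cK_2$ are decompositions of $Z+Y$ and $Y$. Given gadgets on the edges of $Z+Y$, we have
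\begin{equation}\label{id2}
 Z+\Pi(Z+Y)=\sum_{e\in Z}Q_e+\sum_{K\in\cK_1}K^++\sum_{K\in\cK_2}K^-.
\end{equation}
The graph $Y$ does not appear as a summand, so its edges need not be present in our random graph. If the vertices involved are distinct, then $K^-$ and $K^+$ are the boundaries of sites of types $1$ and $2$ with core $K$.

A \emph{request of size $s$} is a graph with $s$ edges and maximum degree at most $qn/\ell^3$, together with a list of at least $n^g/3$ gadgets on each edge. A packing \emph{meets} the request if at least one listed gadget lies in it.

\begin{lemma}\label{lpool}
Fix a sparse graph $F_0$ and a collection of requests containing at most $\exp(s\ell^2)$ of each size $s\ge1$. Wvhp a binomial subgraph of $K_n-F_0$ with edge probability $q\ell^{O(1)}$ contains a packing that meets all these requests.
\end{lemma}
\begin{proof}
Let $B_0$ contain each clique of $K_n-F_0$ independently with probability $qn^{2-r}$. Let $B$ consist of the members of $B_0$ that share no edge with another member. It is enough to show that whp $B$ meets every request. Indeed, Lemma~\ref{lspread} applies to the union of $B_0$, and we can then condition on success and use Theorem~\ref{thspread}.

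Put $\mu=n^g(qn^{2-r})^{h-1}=n^{r-2}q^{h-1}$. Fix a request of size $s$, and let $X$ count the listed gadgets lying in $B_0$. Only $o(n^g)$ gadgets on any pair have a petal meeting $F_0$ in an edge, so $\E X\ge s\mu/4$.

Condition on one gadget lying in $B_0$. Consider listed gadgets, on any pair $e$, that share with it exactly the petals $P_f$ with $f\in F$, where $\emptyset\ne F\subseteq Q_e-e$. There are $O(1)$ choices for these petals and their labelling. Put $v=v(F)$. If $V(F)$ contains both ends of $e$, then the expected number of such gadgets in $B_0$ is
\begin{equation}\label{over}
 O\bigl(n^{r-v}q^{h-1-e(F)}\bigr)=O(\mu/w),
\end{equation}
by \eqref{bal1} applied to $F+e$. Otherwise the degree bound on the request leaves $O(n^{r-v}q/\ell^3)$ choices for the rest of $Q_e$. The expected number is then $O(n^{r-v}q^{h-e(F)}/\ell^3)=O(\mu/\ell^3)$, by \eqref{bal2}.

Thus $\overline\Delta=O(\mu\E X/\ell^3)$, and Janson's inequality gives $\Pr(X\le s\mu/8)\le\exp(-\Omega(s\ell^3))$. Whp $X>s\mu/8$ for all requests.

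Finally, for a pair $e$, count the gadgets on $e$ in $B_0$ together with an extra clique of $B_0$ sharing an edge with a petal. This polynomial has expectation $O(q\mu)$. A derivative that fixes some petal has expectation $O(\mu/w)$, as in \eqref{over} with $v=v(F+e)$. A derivative that fixes only the extra clique has expectation $O(\mu/n)$, since this clique contains a new vertex of the gadget. By the Kim--Vu inequality, whp for every $e$ only $o(\mu)$ gadgets on $e$ lie in $B_0$ but not in $B$. So $B$ meets every request.
\end{proof}

We shall choose gadgets greedily. In a process that chooses $O(s)$ new vertices altogether, call a vertex \emph{saturated} once it has been chosen at least $cs/n$ times, where $c$ is a large constant. Then at most one tenth of the possible choices at any step include a saturated vertex. If we avoid such choices, each vertex is chosen $O(s/n+1)$ times. Moreover, while the petals already used form a graph of maximum degree $O(qn)$, only an $o(1)$ fraction of the gadgets on any pair reuse a petal.

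\begin{lemma}\label{lall}
Wvhp $G(n,q\ell^{O(1)})$ contains a packing $B$ with the following property. For every graph $H$ on $[n]$ with $\Delta(H)\le qn/\ell^3$, there are gadgets in $B$ on all edges of $H$, with no petal used twice, such that each vertex is new in $O(e(H)/n+\ell)$ of them.
\end{lemma}
\begin{proof}
Split the random graph into $\lceil3\ell\rceil$ colour classes. We find a packing in each class that serves half the edges of any such $H$; these packings can then be used in succession.

Let $s=e(H)$, and choose gadgets one at a time, avoiding saturated vertices and used petals. A state of this process in which more than $s/2$ edges are unserved defines a request: the unserved edges, with their permitted gadgets. Over all $H$ with $s$ edges, there are $n^{O(s)}$ conceivable states. So Lemma~\ref{lpool} provides a packing in which the process can always continue from such a state.
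\end{proof}

\subsection{One round}

A \emph{defect} is a non-empty divisible graph with at most $C_0=e(\Gamma_2)$ edges and no isolated vertices. It has at most $C_0$ vertices. The defects in a \emph{family} are required to be edge-disjoint, and the \emph{load} of a vertex is the number of them that contain it.

\begin{lemma}\label{lround}
There is a constant $C_1\ge1$ such that, for each fixed $\eta>0$, wvhp $G(n,q\ell^{O(1)})$ contains a decomposable graph $T$ with the following property. Let $\cD$ be a family of $s$ defects, edge-disjoint from $T$, with loads at most $qn/\ell^4$. Then $T+\sum_{Z\in\cD}Z$ can be partitioned into cliques and at most $C_1\eta s$ defects. Moreover, there is a set of at most $\eta s$ \emph{failed} members of $\cD$ such that each vertex $v$ has load at most
\[
 C_1\bigl(f(v)+s/n+1\bigr)
\]
in the new family, where $f(v)$ is the number of failed defects containing $v$.
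\end{lemma}
\begin{proof}
We first fix a \emph{template} for each isomorphism type $Z$ of defect. Call the vertices of $Z$ \emph{old}. Put a gadget on each edge of $Z$, and let $Z'=Z^+$. This graph is divisible, and none of its edges joins two old vertices. By Theorem~\ref{thdense}(a), choose an absorber $Y$ for $Z'$ in which $V(Z')$ is independent. Put a gadget on each edge of $Z'+Y$. All the new vertices introduced are distinct.

By \eqref{id1} and \eqref{id2}, $Z$ plus all the petals is a sum of cliques and boundaries of sites. The old vertices are independent in $Z'+Y$, so \emph{each site contains at most one old vertex}, and this lies in its core. Take it as the root; if there is none, take any core vertex. Index the sites of all the templates by a finite set of \emph{positions} $c$.

Let $\eta'$ be small in terms of $\eta$, and let $\lambda$ be large in terms of $\eta'$. Split $[n]$ into halves $U_1,U_2$. In separate colour classes, use Lemma~\ref{lsite} with parameters $\eta',\lambda$ to find a graph $A_{c,i}$ for each position $c$ and half $U_i$. Condition on these classes, whose union $F_0$ is sparse wvhp. We shall find a packing $B$ in one further class, and take $T$ to be the union of $B$ and the $A_{c,i}$.

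Given $\cD$, a \emph{filling} assigns a point of $[n]$ to every new vertex in the template of every defect. Call it \emph{bad} if there are $c$, $i$ and a set $J$ of at least $\eta's$ defects having position $c$ such that:
\begin{itemize}
\item the position-$c$ sites of the defects in $J$ have their roots in $U_i$, with multiplicities at most $qn/\ell$; and
\item $A_{c,i}$ does not absorb all but $\eta'|J|$ of these sites.
\end{itemize}
In a uniformly random filling, the position-$c$ sites of different defects are independent random sites, given their roots. So the filling is bad with probability $O(2^se^{-\lambda\eta's})$.

We build a filling in four stages, in which we choose in turn the gadgets on the graphs $Z$, the new vertices of the graphs $Y$, the gadgets on the graphs $Z'$, and the gadgets on the graphs $Y$. A \emph{step} chooses one gadget, or all the new vertices of one $Y$. A choice is \emph{permitted} if:
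\begin{enumerate}
\item[(i)] it at most doubles the conditional probability that a uniformly random completion of the filling is bad;
\item[(ii)] its vertices are unsaturated, and differ from each other and from the other vertices of the same template;
\item[(iii)] it reuses no petal, and no pair as an edge of a graph $Y$.
\end{enumerate}
By Markov's inequality at least half of all choices satisfy (i). Conditions (ii) and (iii) exclude a fraction at most $1/10+o(1)$. So at least a third of all choices are permitted. In particular, the second stage can always be carried out.

In each of the other stages, the pairs awaiting a gadget are distinct and form a graph of maximum degree $O(qn/\ell^4)$. If there are more than $\eta's$ of them, then with their permitted gadgets they form a request. This request is determined by $\cD$ and the choices made so far, for which there are $n^{O(s)}$ possibilities. Let $B$ be given by Lemma~\ref{lpool} for all these requests. Then in each stage we can choose permitted gadgets lying in $B$ until at most $\eta's$ pairs remain. We \emph{drop} the defects to which these pairs belong, and release their petals.

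The number of steps is at most $s$ times a constant depending only on $r$. So if $\lambda$ is large, the conditional probability of a bad filling is still less than $1$ at the end. Complete the filling in any way that is not bad.

For the defects that were not dropped, apply the identities \eqref{id1} and \eqref{id2}. For each $c$ and $i$, let $J$ be the set of these defects whose position-$c$ site has its root in $U_i$. The root multiplicities are $O(qn/\ell^4)$. As the filling is not bad, either $|J|<\eta's$, or $A_{c,i}$ absorbs all but $\eta'|J|$ of these sites. Unused members of $B$ remain as cliques, and unused graphs $A_{c,i}$ keep their decompositions.

What is left consists of the dropped defects and the boundaries of the unabsorbed sites. Say that a defect has failed if it was dropped or has an unabsorbed site. There are $O(\eta's)\le\eta s$ of these, and each leaves $O(1)$ new defects. A vertex of a new defect is either an old vertex of a failed defect or was chosen as a new vertex, and each vertex was chosen $O(s/n+1)$ times. These implicit constants depend only on $r$, which gives $C_1$.
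\end{proof}

\subsection{Iterating}

A failure can increase the load at a root by a constant factor. We therefore have to choose with some care which defects to treat in each round.

\begin{proof}[Proof of Theorem~\ref{thabs}]
Take $q=p/\ell^{O(1)}$ and $\eta=1/(8C_0C_1)$. In separate colour classes, find a packing $B$ as in Lemma~\ref{lall} and $\ell^4$ graphs $T_1,T_2,\ldots$ as in Lemma~\ref{lround}. Let $A$ be their union. It suffices to treat divisible $L$ with $\Delta(L)\le qn/\ell^5$.

By Theorem~\ref{thdense}(b), $L$ has an absorber $Y$ on $[n]$ with $\Delta(Y)=O(qn/\ell^5)$. Choose gadgets in $B$ on the edges of $L+Y$ using Lemma~\ref{lall}. By \eqref{id2}, the union of $L$ and $B$ splits into cliques and a family of defects $K^\pm$. Their loads are $O(qn/\ell^5)$, and so are at most $\Delta=qn/(3\ell^4)$.

In round $t$ we apply $T_t$ to a subfamily of $s_t$ of the current defects, with loads at most $3\Delta$. This reduces the number of defects by at least $s_t/2$, so $\sum s_t\le2n\Delta$. Put $\theta=3C_1\Delta$. Let $\beta$ be the sum of $C_1(s_t/n+1)$ over the rounds completed so far, and note that $\beta\le\theta$. Give each vertex the weight
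\[
 \psi(v)=\exp\bigl((\operatorname{load}(v)-\beta)/\theta\bigr),
\]
and give each defect the largest weight of its vertices. We shall ensure that $\sum_v\psi(v)$ never increases. Then all weights lie in $[1/e,en]$, and all loads are $O(\Delta\ell)$.

Divide the current defects into $O(\ell)$ classes, each with weights in an interval $[\psi_0,2\psi_0)$. From the largest class, choose a maximal subfamily with loads at most $3\Delta$, and let $s$ be its size. Every other member of the class contains one of the $O(s/\Delta)$ vertices where this limit is reached, so the class has $O(s\ell)$ members. Thus the subfamily contains an $\Omega(\ell^{-2})$ fraction of all defects.

Apply $T_t$ to this subfamily. Suppose that $v$ lies in $k(v)$ of the chosen defects, of which $f(v)$ fail. Both $k(v)$ and $C_1f(v)$ are at most $\theta$, so $\psi(v)$ is multiplied by at most
\[
 \exp\Bigl(\frac{C_1f(v)-k(v)}\theta\Bigr)\le1-\frac{k(v)}{2\theta}+\frac{2C_1f(v)}\theta.
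\]
Now $\sum_v\psi(v)k(v)\ge s\psi_0$ and $\sum_v\psi(v)f(v)\le2C_0\eta s\psi_0$. By the choice of $\eta$, the total weight does not increase.

Each round removes an $\Omega(\ell^{-2})$ fraction of the defects, so none is left after $O(\ell^3)$ rounds. The unused $T_t$ are decomposable, and hence so is $A+L$.
\end{proof}

\section{Proof of Theorems~\ref{thleave} and~\ref{thexact}}\label{sec_main}

Two tasks remain: to cover most edges outside the graph $A$ of Theorem~\ref{thabs}, and to arrange divisibility. The graph $A$ may be irregular, and we compensate for this by weighting the cliques.

\begin{lemma}\label{lcover}
Fix $b$, let $C$ be large in terms of $b$ and $r$, and let $p=\Theta(n^{-2/(r+1)}\ell^C)$. Form $G_1$ by keeping each edge of $G=G(n,p)$ with probability $1/\ell$, and let $A\subseteq G_1$ be determined by $G_1$. Then wvhp $G-A$ has a packing whose leave has maximum degree at most $pn/\ell^b$.
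\end{lemma}
\begin{proof}
Here \eqref{bal1} holds with $p$ in place of $q$ and $w=\Theta(\ell^C)$. Condition on $G_1$. We may assume that its degrees are at most $2pn/\ell$ and its codegrees at most $p^2n+\ell^2$. The graph $G_0=G-G_1$ is a binomial subgraph of $K_n-G_1$ with some edge probability $p'\sim p$. Put
\[
 J=G_1-A,\qquad D=\binom{n-2}{r-2}(p')^{h-1},\qquad y(v)=\frac{(r-2)d_J(v)}{np'}.
\]
Thus $y(v)=O(1/\ell)$. Let $\bar y$ be the average of the $y(v)$.

Give weight $1$ to each clique with one edge in $J$ and the rest in $G_0$. Give each clique $K\subseteq G_0$ the weight
\[
 1-\sum_{v\in K}y(v)+\frac{r-1}2\,\bar y.
\]
Up to errors of $Dn^{-\Omega(1)}$, the expected weight of the cliques on an edge of $J$ is $D$. On an edge $uv$ of $G_0$, the two kinds of clique contribute in expectation
\[
 D\Bigl(y(u)+y(v)+\frac{r-3}2\bar y\Bigr)\quad\text{and}\quad D\Bigl(1-y(u)-y(v)-\frac{r-3}2\bar y\Bigr),
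\]
whose sum is again $D$. The errors come mainly from $r$-sets containing further edges of $G_1$, and are controlled by the degree and codegree bounds.

Select each clique independently with probability half its weight. Suppose that we fix $v\ge3$ vertices and regard the relevant pairs among them as present. The expected number of selected cliques containing them is then
\[
 O\bigl(n^{r-v}p^{h-\binom v2}\bigr)=O(D/w).
\]
By the Kim--Vu inequality, wvhp each edge of $G-A$ lies in $(1\pm\ell^{O(1)}w^{-1/2})D/2$ selected cliques, and any two edges lie in at most $\ell^{O(1)}D/w$. Also, wvhp all degrees in $G-A$ are $\Theta(pn)$.

Note that $D=\Theta(w^{h-1})$. Apply Theorem~\ref{thnibble} with $\delta=1/(2h)$ to the hypergraph whose vertices are the edges of $G-A$ and whose hyperedges are the selected cliques. For the sets $\mathcal F$, take the selected cliques through each vertex of $G$. For large $C$ the hypotheses hold. The resulting packing misses a fraction $O(\ell^{O(1)}w^{-1/2}+D^{-\eps})$ of the edges at each vertex, and this is $o(\ell^{-b})$.
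\end{proof}

\begin{lemma}\label{ldiv}
There is a constant $a$ such that wvhp $S=G(n,n^{-2/(r+1)}\ell^a)$ has the following property. For every graph $H$ on $[n]$ there is $L\subseteq S$ such that $d_L(v)\equiv d_H(v)\pmod{r-1}$ for all $v$, $e(L)\equiv e(H)\pmod h$, and
\[
 e(L)\le\frac12\sum_v\bar d_H(v)+O(n/\ell).
\]
\end{lemma}
\begin{proof}
Split $S$ into two colour classes. Wvhp any $n/\ell$ vertices span more than $rn$ edges of the first, and the second contains a packing $B$ as in Lemma~\ref{lall}. Let $L'$ be a maximal subgraph of the first class with $d_{L'}(v)\le\bar d_H(v)$ for all $v$. Among the vertices where this inequality is strict, every edge of the first class belongs to $L'$. So there are fewer than $n/\ell$ such vertices.

Let $f(v)\in\{0,\ldots,r-2\}$ be congruent to $d_{L'}(v)-d_H(v)$ modulo $r-1$. Add $r-1$ to $f$ at a large but bounded number of vertices, choosing this number so that
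\[
 \sum_vf(v)\equiv2(e(L')-e(H))\pmod{r(r-1)}.
\]
Now $f$ is bounded, has even sum, and has sufficiently many non-zero values, so it is the degree sequence of a graph $F$. This graph has $O(n/\ell)$ edges. Choose gadgets in $B$ on its edges. Since $F+F^-$ is a sum of cliques, $L=L'+F^-$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thexact}]
Let $a$ be large enough for Theorem~\ref{thabs} and Lemma~\ref{ldiv}, and put $b=a+2$. Let $C\ge a+b+1$ be large enough for Lemma~\ref{lcover}, and put $p_0=n^{-2/(r+1)}\ell^C$.

Suppose first that $p_0/2\le p\le2p_0$. Find $A\subseteq G_1$ by Theorem~\ref{thabs}, and then a packing of $G-A$ by Lemma~\ref{lcover}. Let $G'\supseteq G$ be divisible, with $\Delta(G'-G)\le pn/\ell^b$. The leave of our packing, together with $G'-G$, is a divisible graph of maximum degree at most $2pn/\ell^b\le(p/\ell)n/\ell^a$. Its union with $A$ is decomposable, and hence so is $G'$. The failure probability is $O(n^{-4})$.

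For general $p\ge p_0$, let $N=\lfloor p/p_0\rfloor$ and $p^*=p/N$. Split $G$ into classes $G^{(i)}$ and $S^{(i)}$, $1\le i\le N$, of densities $p^*(1-\ell^{-b-1})$ and $p^*\ell^{-b-1}$. As $N\le n$, whp every $G^{(i)}$ has the property just proved, and every $S^{(i)}$ has maximum degree $O(p^*n\ell^{-b-1})$ and the property in Lemma~\ref{ldiv}.

Given $G'$, use Vizing's theorem to split $G'-G$ into graphs $X_1,\ldots,X_N$ of maximum degree at most $p^*n/\ell^C+2$. Put $L_0=L_N=\emptyset$. For $i=1,\ldots,N-1$ in turn, choose $L_i\subseteq S^{(i)}$ so that
\[
 G^{(i)}+(S^{(i)}-L_i)+L_{i-1}+X_i
\]
is divisible. The corresponding graph for $i=N$ is then divisible too, because these $N$ graphs partition $G'$. Each is obtained from $G^{(i)}$ by adding a graph of maximum degree $O(p^*n\ell^{-b-1})$, so each is decomposable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thleave}]
Let $C$ and $a$ be as in Theorem~\ref{thexact} and Lemma~\ref{ldiv}, and let $p\ge n^{-2/(r+1)}\ell^{C+a+1}$. Split $G=G(n,p)$ into a class $S$ of density $n^{-2/(r+1)}\ell^a$ and the remainder $G^{(1)}$. Take $L\subseteq S$ from Lemma~\ref{ldiv} with $H=G$. Then $G-L$ is divisible and contains $G^{(1)}$, and whp $\Delta(S)=o(pn/\ell^C)$. By Theorem~\ref{thexact} applied to $G^{(1)}$, whp $G-L$ is decomposable. So $L$ is the leave of a packing, and it has the required size.
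\end{proof}

\section{Open questions}\label{sec_q}

The power of $\log n$ in our results is far from optimal, and Yuster's conjecture in its exact form remains open. It is natural to expect that a random divisible graph has a decomposition at the density where every edge first lies in a clique, which has order $(n^{2-r}\log n)^{1/(h-1)}$. Our proof uses a fresh part of the random graph in each round. To come within a constant factor one would presumably have to use the same part repeatedly.

The proof of Lemma~\ref{lent} makes little use of the fact that edges have size two. Does the analogue of Theorem~\ref{thexact} hold for clique decompositions of random $t$-uniform hypergraphs? The reduction in Section~\ref{sec_abs} would have to deal with prescribed sets of up to $t-1$ vertices, where we needed only single roots.

Finally, the new decomposition in Section~\ref{sec_ent} is obtained by counting, and we have no efficient way to construct it. Can a triangle packing of $G(n,p)$ with a leave of $O(n)$ edges be found in polynomial time when $p=n^{-1/2+\eps}$?

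\end{document}
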